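\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=16cm,textheight=22cm,centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbf{F}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Nr}{\mathrm{Nr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vo}{\mathfrak{o}}
\newcommand{\vp}{\mathfrak{p}}
\newcommand{\vq}{\mathfrak{q}}
\newcommand{\va}{\mathfrak{a}}
\newcommand{\vc}{\mathfrak{c}}
\newcommand{\vd}{\mathfrak{d}}
\newcommand{\ve}{\mathfrak{e}}
\newcommand{\vf}{\mathfrak{f}}
\newcommand{\vn}{\mathfrak{n}}
\newcommand{\vr}{\mathfrak{r}}
\newcommand{\vM}{\mathfrak{M}}
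\newcommand{\vN}{\mathfrak{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bs}{\mathbf{s}}

\title{A Burgess inequality for $\GL_2\times\GL_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a fixed cuspidal representation of $\GL_2$ over a number field, and let $\chi$ be a ray class character whose conductor is cube-free of norm $q$. We prove a power saving in the partial sums of $\lambda_\pi(\vn)\chi(\vn)$ as soon as their length exceeds $q^{1/2+\epsilon}$. This is the fourth root of the conductor of $\pi\otimes\chi$, as in Burgess's theorem on short character sums. The Burgess-like subconvex bound gives the range $q^{3/4+\epsilon}$, and the Weyl bound would give only $q^{2/3+\epsilon}$. We deduce bounds of sub-Weyl strength for $L(s,\pi\otimes\chi)$ near the line $\Re s=1$. The main tool is an estimate for traces of arbitrarily long products of hypergeometric matrices.
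\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Burgess's Inequality}

In the early 1960's, Burgess \cite{Bu63} proved that a primitive Dirichlet character $\chi$ of cube-free modulus $q>1$ satisfies, for every integer $r\geq 1$,
\begin{equation}\label{Burgess}
\sum_{n\le X}\chi(n)\ll_{r,\epsilon} q^{\epsilon}X\Big(\frac{q^{(r+1)/4r}}{X}\Big)^{1/r}.
\end{equation}
The case $r=2$ gives the subconvex bound $L(1/2,\chi)\ll q^{3/16+\epsilon}$. Large values of $r$ give something that this bound does not: a power saving once $X$ exceeds the fourth root of the conductor.

Now let $\pi$ be a fixed unitary cuspidal representation of $\GL_2$ over a number field $\F$ of degree $d$, with Dirichlet coefficients $\lambda(\vn)$. Let $\chi$ be a Hecke character of finite order, with conductor $\vq$ of norm $q$. Then $\pi\otimes\chi$ has conductor of size $q^2$. We study
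$$S(X):=\sum_{\Nr(\vn)\le X}\lambda(\vn)\chi(\vn).$$
A bound $L(1/2+it,\pi\otimes\chi)\ll q^{\alpha+\epsilon}$, polynomial in $t$, gives a power saving in $S(X)$ for $X\geq q^{2\alpha+\epsilon}$. Over $\mathbb{Q}$, Duke, Friedlander \& Iwaniec \cite{DFI93} obtained the first $\alpha<1/2$, and Bykovski\u{\i} \cite{By96} and Blomer \& Harcos \cite{BH08} reached $\alpha=3/8$. Over number fields, the period method of Venkatesh \cite{Ve10} and Michel \& Venkatesh \cite{MV10} led Wu \cite{Wu14} to $\alpha=1/2-(1-2\theta)/8$, where $\theta$ is an exponent towards the Ramanujan conjecture. Wu made the dependence on $\pi$ explicit in \cite{Wu17}, which is the starting point of this paper, and Yang \cite{Ya23} removed $\theta$.

These results are counterparts of the case $r=2$ of \eqref{Burgess}, and they stop at $X=q^{3/4}$. For general characters of prime conductor we know of no better range in the literature. The Weyl exponent $\alpha=1/3$ would reach $X=q^{2/3}$. It is known in special cases, such as quadratic twists \cite{CI00} and high powers of a fixed prime \cite{BM15}. For prime power moduli Ghosh \& Mallesham \cite{GM22} go slightly below $q^{2/3}$.

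We prove a counterpart of \eqref{Burgess} for large $r$. Its precise form is Theorem \ref{MainThm}. Here are two consequences.

\begin{corollary}\label{CorSum}
Assume that $\vq$ is cube-free, and let $0<\kappa\le 1/2$. Then
$$S(X)\ll_{\F,\pi,\kappa}X^{1-\frac{\kappa^2}{30d}}\qquad\text{for all } X\geq q^{\frac12+\kappa}.$$
\end{corollary}

\begin{corollary}\label{CorL}
Assume that $\vq$ is cube-free. Let $r\geq2$ be an integer and $\sigma=1-1/(2r+2d+8)$. Then
$$L(\sigma+it,\pi\otimes\chi)\ll_{\F,\pi,r,\epsilon}(1+|t|)^{d}\,q^{\left(\frac12+\frac1{2r}\right)(1-\sigma)+\epsilon}.$$
\end{corollary}

To get the range of Corollary \ref{CorSum} from the critical line one would need $\alpha=1/4$. In Corollary \ref{CorL}, interpolation from the Burgess and Weyl exponents would give the coefficients $3/4$ and $2/3$ in front of $1-\sigma$. Our bound is therefore of Weyl strength for $r=3$, which is the line $\sigma=15/16$ if $\F=\mathbb{Q}$, and of sub-Weyl strength for $r\geq4$.

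\begin{remark}
We do not improve the exponent at the central point, and we do not track the dependence on $\pi$. The Ramanujan conjecture is not assumed, and $\vq$ need not be prime to the conductor of $\pi$.
\end{remark}

\begin{remark}
A zero-free half-plane for $L(s,\pi\otimes\chi)$, uniform in $\chi$, would give cancellation from $X=q^{\epsilon}$ on. Such half-planes have recently been announced in degree one \cite{Op26,Li26}. We know of none for a general cuspidal $\pi$, and these works are not used here.
\end{remark}

\subsection{Amplification at the Limit of the Large Sieve}

Take $\F=\mathbb{Q}$ and $q$ prime for this discussion. Following Bykovski\u{\i} (see also \cite{BH08,FKM15}), we regard the fixed cusp form as a form of level $q$. As in \cite{Ve10,MV10,Wu17}, its archimedean component is a bump function in the Kirillov model. We use an amplifier of length $E=qH/X$, where $H$ is a small power of $q$. After Cauchy--Schwarz, the diagonal contributes $XH^{-1/2}$ to $S(X)$. Poisson summation turns the remaining terms into bilinear forms with the hypergeometric kernel
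$$K(k,m)=\frac1q\sum_{z\bmod q}\chi(z)\chi(z+m)\bar\chi(z+k),\qquad 0<|k|,|m|\lesssim E^2 .$$
The full $q\times q$ matrix $K$ has operator norm at most $1$, and this returns exactly the trivial bound for $S(X)$. However, if $X\geq q^{1/2+\kappa}$, then $E^2$ is smaller than $q$ by a power, so only a corner of the matrix occurs. Theorem \ref{BilThm} says that the norm of such a corner is a negative power of $q$.

\subsection{Traces of Long Products}

The corner does not change if $K$ is replaced by a smooth average of the matrices $K_s(k,m)=K(k,m)e^{2\pi i s(m-k)/q}$ over small $s$. We show that the trace of
$$K_{s_1}K_{s_2}^*\cdots K_{s_{2n-1}}K_{s_{2n}}^*$$
is $O_n(1)$ whenever the $s_i$ take at least $n+2$ values. Hence the averaged matrix has very few large singular values. On the other hand, $K$ is homogeneous in $(k,m)$, so dilation turns one large singular value of a corner into many. Comparing these two facts gives the saving.

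Several ingredients have precedents. Shkredov \cite{Shk21}, Pascadi \cite{Pa25} and Blomer \& Pascadi \cite{BP26} bound bilinear forms with Kloosterman sums through traces of products, and Shkredov already reaches lengths $q^{1-\epsilon}$. Their matrices come from a representation of $\SL_2(\mathbb{Z}/q\mathbb{Z})$, so that the traces are values of a character. No such group is available here, and we treat the trace as a character sum in $2n$ variables. Comparing a trace with a multiplicity goes back to Sarnak \& Xue \cite{SX91}, and the use of dilations recalls Burgess's own argument. Deducing pointwise bounds for algebraic sums from their moments is an idea used by Xu \cite{Xu20} and by Fouvry, Kowalski, Michel \& Sawin \cite{FKMS25}.

\subsection{Organization of the Paper}

In \S2 we state the two main theorems and derive them from lemmas proved later. The local estimates are in \S3, the central one being Proposition \ref{LocTrace}. The global estimates are in \S4. All the $\ell$-adic cohomology is collected in the Appendix, \S5.

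\section{Sketch and First Reductions}

\subsection{Notations and Main Results}

We use the following notations.
\begin{itemize}
\item $\F$ is a number field of degree $d$, with ring of integers $\vo$ and different $\vd$.
\item For $x\in\F_\infty=\F\otimes\mathbb{R}$, $|x|_v$ is the usual modulus of $x_v\in\mathbb{R}$ or $\mathbb{C}$. We put $\|x\|=\max_v|x|_v$, $\Nr(x)=\prod_v|x|_v^{[\F_v:\mathbb{R}]}$ and $e(x)=\exp(2\pi i\Tr x)$. The measure on $\F_\infty$ gives $\F_\infty/\vo$ volume $1$, and $\widehat V(x)=\int V(y)e(-xy)\,dy$.
\item $\cB(Z)=\{m\in\vo: 0<\|m\|\le Z^{1/d}\}$.
\item $\pi$ has conductor $\vN$ and unitary central character $\omega$, and $\lambda$ vanishes on non-integral ideals.
\item $\chi$ has finite order and conductor $\vq$, with $q=\Nr(\vq)$. It vanishes on ideals not prime to $\vq$.
\item $\|\cdot\|_2$ is the $\ell^2$-norm of a sequence. For a matrix, $\|\cdot\|_{S^p}$ is the $\ell^p$-norm of the singular values.
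\end{itemize}
Implied constants may depend on $\F$, $\pi$, $r$ and $\epsilon$. The number $\epsilon>0$ is arbitrarily small and may change from line to line. \emph{Negligible} means $O_A(q^{-A})$ for every $A$. We use three standard facts.
\begin{itemize}
\item[(F1)] Distinct points of a fractional ideal $\mathfrak b$ are at distance at least $\Nr(\mathfrak b)^{1/d}$. So a ball of radius $R$ contains $O(1+R^d/\Nr(\mathfrak b))$ of them.
\item[(F2)] There are $O(N^\epsilon)$ ideals of norm $N$, and an ideal has $O(Z^\epsilon)$ generators in $\cB(Z)$. So an element of $\cB(Z)$ has $O(Z^\epsilon)$ divisors in $\cB(Z)$.
\item[(F3)] The Rankin--Selberg bound $\sum_{\Nr(\vn)\le X}|\lambda(\vn)|^2\ll X$ holds.
\end{itemize}

\begin{theorem}\label{MainThm}
Assume that $\vq$ is cube-free. For every integer $r\geq2$ and $1\le X\le q^{9/10}$,
$$S(X)\ll q^{\epsilon}X\Big(\frac{q^{(r+1)/2r}}{X}\Big)^{\frac1{2r+2d+8}}.$$
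\end{theorem}

\begin{proof}
Put
\begin{equation}\label{Param}
H=\big(X^2q^{-1-1/r}\big)^{\frac1{2r+2d+8}},\qquad E=qH/X,\qquad M=XE=qH.
\end{equation}
The claim is $S(X)\ll q^\epsilon XH^{-1/2}$. The right side grows like a positive power of $X$, so it suffices to bound $S(X)-S(X/2)$. By (F3) we may assume that $H\geq1$ and that $q$ is large. Since $(4/5-1/r)/(r+5)\le1/10$, we have
\begin{equation}\label{Ranges}
H^2\le q^{1/10}\le q/X,\qquad E\geq q^{1/10}H.
\end{equation}
By \eqref{Smooth} it is enough to bound each of the smooth sums $S_\va$. Lemma \ref{Ampl} gives $S_\va\ll q^\epsilon E^{-1}(|\cT|+X)$, where $\cT$ is the amplified sum \eqref{DefT}. Inserting Proposition \ref{OffDiag} into Lemma \ref{Square}, we get
$$|\cT|^2\ll q^{1+\epsilon}\Big(M+\frac{M^2}{H}\sum_c\frac{\Nr(\ve_c)}{\Nr(c)}\Big).$$
Here $0<\|c\|\ll M^{1/d}$, the ideal $\ve_c$ divides $\vq$, and $c\in\vq\ve_c$. By (F2) the sum over $c$ is $O(q^{\epsilon-1})$. Thus $|\cT|^2\ll q^{1+\epsilon}M=q^\epsilon X^2E^2/H$. Since $E\geq H$, the claim follows.
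\end{proof}

\begin{proof}[Proof of Corollaries \ref{CorSum} and \ref{CorL}]
Let $D(s)=\sum\lambda(\vn)\chi(\vn)\Nr(\vn)^{-s}$. It differs from $L(s,\pi\otimes\chi)$ by Euler factors at primes dividing $\vN$, which are bounded above and below for $\Re s\geq1/2$. By \cite[Corollary 1.1]{Wu17} with $\theta=7/64$ \cite{BB11}, or by \cite{Ya23},
\begin{equation}\label{WuBd}
D(1/2+it)\ll\big(q(1+|t|)^d\big)^{0.41}.
\end{equation}

For $q^{1/2+\kappa}\le X\le q^{9/10}$, take $r=\lceil1/\kappa\rceil$ in Theorem \ref{MainThm}. This gives $S(X)\ll X^{1-\kappa^2/(2d+16)+\epsilon}$. For $X>q^{9/10}$, smooth the cutoff over an interval of length $X/\Delta$. Mellin inversion, \eqref{WuBd}, (F2) and (F3) give
$$S(X)\ll X^{1/2}q^{0.41}\Delta^{d}+X^{1+\epsilon}\Delta^{-1/2}.$$
With $\Delta=X^{1/(50d)}$ this is $O(X^{1-1/(100d)+\epsilon})$. Corollary \ref{CorSum} follows.

For Corollary \ref{CorL}, split $D(\sigma+it)$ by a smooth dyadic partition of unity. By \eqref{WuBd}, the piece supported on $X/2\le \Nr(\vn)\le 2X$ is $O((1+|t|)^dq^{0.41}X^{1/2-\sigma})$. In particular the decomposition remains valid for $\sigma>1/2$. The pieces with $2X>q^{9/10}$ contribute $O((1+|t|)^dq^{0.9(1-\sigma)-0.04})$, which is acceptable because $1-\sigma\le1/14$. Each of the other pieces satisfies the required bound by Theorem \ref{MainThm} and partial summation.
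\end{proof}

For an ideal $\vf$ of norm $Q$ and a primitive character $\eta$ of $(\vo/\vf)^\times$, extended by zero, define a matrix indexed by $\vo/\vf$ by
\begin{equation}\label{DefK}
K(k,m)=K_\eta(k,m):=\frac1Q\sum_{z\bmod\vf}\eta(z)\eta(z+m)\bar\eta(z+k).
\end{equation}
Convolution by $Q^{-1/2}\eta$ is a contraction, by the evaluation of Gauss sums. So $K$ is a product of three contractions, and is itself a contraction. For units $u$ modulo $\vf$ we have
\begin{equation}\label{Homog}
K(uk,um)=\eta(u)K(k,m).
\end{equation}

\begin{theorem}\label{BilThm}
Assume that $\vf$ is cube-free. Let $r\geq2$ be an integer and $1\le Z\le Q$. For all sequences $\alpha,\beta$ on $\cB(Z)$,
$$\sum_{k,m\in\cB(Z)}\alpha(k)\beta(m)K_\eta(k,m)\ll Q^\epsilon\Big(\frac{Z}{Q^{1-1/r}}\Big)^{\frac1{2r+2}}\|\alpha\|_2\|\beta\|_2 .$$
\end{theorem}

\begin{proof}
Normalize $\|\alpha\|_2=\|\beta\|_2=1$, call the sum $\Sigma$, and put $Z_1=Q^{1-1/r}$. Since $K$ is a contraction, (F1) gives $\Sigma\ll1$. So we may assume that $Z\le Z_1$ and that $Q$ is large. Then $\cB(Z_1)$ injects into $\vo/\vf$. Lemma \ref{GlobTrace} provides a matrix $\widetilde K$ which agrees with $K$ on $\cB(Z_1)\times\cB(Z_1)$ and satisfies $\|\widetilde K\|_{S^{2r+2}}\ll Q^\epsilon$.

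Let $\mathcal U$ be the set of $u\in\cB(Z_1/Z)$ prime to $\vf$. It contains $1$, and counting principal prime ideals gives $|\mathcal U|\gg Q^{-\epsilon}Z_1/Z$. For $u\in\mathcal U$, the sequences $\alpha(\cdot/u)$ and $\beta(\cdot/u)$ are unit vectors supported on the multiples of $u$ in $\cB(Z_1)$. Let $A$ and $B$ be the matrices with these columns. By (F2) each of their rows has $O(Q^\epsilon)$ nonzero entries. By Cauchy--Schwarz their operator norms are therefore $O(Q^\epsilon)$.

By \eqref{Homog}, the diagonal entries of $A^{t}\widetilde KB$ are the numbers $\eta(u)\Sigma$. The $\ell^p$-norm of the diagonal of a matrix is at most its $S^p$-norm. Hence
$$|\mathcal U|^{\frac1{2r+2}}|\Sigma|\le\|A^t\widetilde KB\|_{S^{2r+2}}\ll Q^\epsilon.\qedhere$$
\end{proof}

\subsection{Setup}

We keep the parameters \eqref{Param} and \eqref{Ranges}. Choose a smooth $V_0:\mathbb{R}\to[0,1]$ which is supported in $[1/2,1]$, equals $1$ there at distance at least $1/(10H)$ from the endpoints, and satisfies $V_0^{(j)}\ll_j H^j$. Replacing the sharp cutoff in $S(X)-S(X/2)$ by $V_0(\Nr(\vn)/X)$ costs $O(q^\epsilon XH^{-1/2})$, by Cauchy--Schwarz, (F2) and (F3).

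Let $\va$ run over fixed integral representatives of the narrow class group, and write $\vn=\nu\va^{-1}$ with $\nu\in\va$ totally positive. A fixed smooth partition of unity for the action of the totally positive units gives
\begin{equation}\label{Smooth}
S(X)-S(X/2)=\sum_\va S_\va+O(q^\epsilon XH^{-1/2}),\qquad S_\va:=\sum_{\nu}\lambda(\nu\va^{-1})\vartheta(\nu)V\Big(\frac{\nu}{X^{1/d}}\Big).
\end{equation}
Here $V$ is supported in a fixed compact set of totally positive elements of $\F_\infty^\times$, and its derivatives of order $j\geq 0$ are $O_j(H^j)$. The function $\vartheta$ is defined on $\vd^{-1}$ by three conditions: it is supported on $\va$, it is periodic modulo $\va\vq$, and $\vartheta(\nu)=\chi(\nu\va^{-1})$ for totally positive $\nu\in\va$. Let $\chi_0$ be the primitive character modulo $\vq$ with $\chi_0(u)=\chi(u\vo)$ for totally positive $u$. Then
\begin{equation}\label{Equiv}
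\vartheta(u\nu)=\chi_0(u)\vartheta(\nu)\qquad\text{for $u\in\vo$ prime to $\va\vd\vq$}.
\end{equation}

Fix $\va$ and put $\vM=2\va\vd\vN$. The factor $2$ will remove the zero frequency after Poisson summation. Consider the prime ideals not dividing $\vq$, of norm in $(E,2E]$, which have a generator $\ell\equiv1\bmod\vM$. For each of them choose one such generator with $|\ell|_v\asymp E^{1/d}$ for all $v\mid\infty$, as the unit theorem allows. Let $\cL$ be the set of these generators. Define
\begin{equation}\label{DefT}
w(m):=\sum_{\ell\in\cL,\ \nu\ell=m}\overline{\lambda(\ell)}\,\vartheta(\nu)V\Big(\frac{\nu}{X^{1/d}}\Big),\qquad \cT:=\sum_{m\in\va}\lambda(m\va^{-1})w(m).
\end{equation}
On the support of $w$, the point $m/M^{1/d}$ lies in a fixed compact set $\cK\subset\F_\infty^\times$. By (F2) and (F3) we have $\|w\|_2^2\ll q^\epsilon M$.

A unitary character $\xi$ of $\F_\infty^\times$ has components $\xi_v(y)=|y|^{it_v}(y/|y|)^{n_v}$, with $n_v\in\{0,1\}$ at the real places. Write $|\xi|_v=|t_v|+|n_v|$ and $w_\xi(m)=w(m)\xi(m/M^{1/d})$. For nonzero $c\in\vq\vM$ put
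\begin{equation}\label{DefO}
\cO_c(\xi_1,\xi_2):=\sum_{m_1,m_2}w_{\xi_1}(m_1)\overline{w_{\xi_2}(m_2)}\sum_{\substack{a\in(\vo/c\vo)^\times\\ a\equiv1\bmod\vM}}e\Big(-\frac{m_1a+m_2\bar a}{c}\Big),
\end{equation}
where $\bar a$ is the inverse of $a$ modulo $c$. Let $\ve_c$ be the product of the primes dividing both $\vq$ and $c\vq^{-1}$.

\subsection{Proof of the Main Bound}

\begin{proposition}\label{OffDiag}
Let $c\in\vq\vM$ with $0<\|c\|\ll M^{1/d}$, and let $|\xi_1|_v,|\xi_2|_v\ll q^\epsilon H$ for all $v\mid\infty$. Then
$$\cO_c(\xi_1,\xi_2)\ll q^\epsilon M\,\Nr(c)\,\Nr(\ve_c)\,H^{-1}.$$
\end{proposition}

\begin{proof}
Since $\Nr(c\vq^{-1})\ll H$, every $\ell\in\cL$ is prime to $c$, by \eqref{Ranges}.

\emph{Step 1: Poisson summation.} For $y\in\vo/c\vo$ put
$$G(y)=\frac{q^{1/2}}{\Nr(c)}\sum_{\nu\in\vd^{-1}/c\vd^{-1}}\vartheta(\nu)e(-\nu y/c).$$
The bound $|\vartheta|\le1$, the relation \eqref{Equiv} and the periodicity of $\vartheta$ give, in this order:
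\begin{itemize}
\item[(a)] $\|G\|_2^2\le q$, and convolution by $G$ on $\vo/c\vo$ has norm at most $q^{1/2}$;
\item[(b)] $G(uy)=\bar\chi_0(u)G(y)$ for units $u$ modulo $c$;
\item[(c)] $G$ is supported on the ideal $\vc:=c(\va\vd\vq)^{-1}$, which is contained in $2\vo$.
\end{itemize}
For $i=1,2$ let $V_i=V\xi_i$, $x_i(\ell)=\overline{\lambda(\ell)}\xi_i(\ell/E^{1/d})$ and $\beta_i(j)=\widehat V_i(X^{1/d}j/c)$. Then $\|x_i\|_2^2\ll E$. Poisson summation over $\vd^{-1}$ gives, with a constant $C_\F>0$,
$$\sum_\nu\vartheta(\nu)V_i\Big(\frac{\nu}{X^{1/d}}\Big)e\Big(-\frac{\nu y}c\Big)=C_\F\frac{X}{q^{1/2}}\sum_{j\in\vo}\beta_i(j)G(y-j).$$
Hence $\cO_c=C_\F^2X^2q^{-1}\Sigma$, where $a$ runs as in \eqref{DefO} and
$$\Sigma=\sum_{j_1,j_2,\ell_1,\ell_2}\beta_1(j_1)\overline{\beta_2(j_2)}\,x_1(\ell_1)\overline{x_2(\ell_2)}\sum_aG(\ell_1a-j_1)\overline{G(-\ell_2\bar a-j_2)}.$$
By (c), only $j_1,j_2$ prime to $\vc$ contribute. In particular $j_1j_2\neq0$. By Lemma \ref{Weights} we may assume $\|j_i\|\le J:=q^\epsilon HE^{1/d}$, with a negligible error. Any product of two of the variables $j_i,\ell_i$ then lies in $\cB(Z)$, where by \eqref{Param}
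\begin{equation}\label{SizeZ}
Z:=J^{2d}\ll q^{1-1/r+\epsilon}H^{-2r-6}.
\end{equation}

Let $\ve_i$ be the product of the primes dividing both $j_i$ and $\vq$, and put $N_i=\Nr(\ve_i)$. There are $O(q^\epsilon)$ pairs $(\ve_1,\ve_2)$. We fix one of them and restrict $\beta_1$, $\beta_2$ and $\Sigma$ accordingly. Lemma \ref{Weights} and \eqref{Ranges} give
\begin{equation}\label{BetaBd}
\|\beta_i\|_2^2\ll\frac{\Nr(c)}X\Big(\frac1{N_i}+\frac1{H^2}\Big).
\end{equation}
It remains to prove
\begin{equation}\label{Goal}
\Sigma\ll q^{1+\epsilon}E\,\frac{\Nr(c)}{X}\,\frac{\Nr(\ve_c)}H .
\end{equation}

\emph{Step 2: the case $N_1N_2>H^2$.} By (b) we have $G(\ell y-j)=\bar\chi_0(\ell)G(y-j\bar\ell)$. So (a) gives
$$\sum_{y\bmod c}\Big|\sum_{j,\ell}\beta_i(j)x_i(\ell)G(\ell y-j)\Big|^2\le q\sum_{j\ell'\equiv j'\ell\bmod c}|\beta_i(j)\beta_i(j')x_i(\ell)x_i(\ell')|.$$
By \eqref{SizeZ} and (F1) the congruence is an equality. By (F2) the right side is $O(q^{1+\epsilon}E\|\beta_i\|_2^2)$. Cauchy--Schwarz in $a$ now yields $\Sigma\ll q^{1+\epsilon}E\|\beta_1\|_2\|\beta_2\|_2$. Together with \eqref{BetaBd}, this proves \eqref{Goal}.

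\emph{Step 3: the case $N_1N_2\le H^2$.} Let $\ve$ be one of $\ve_1,\ve_2$ of least norm. Write $\vq=\vq'\vq''$, where $\vq''$ is the part of $\vq$ supported on the primes dividing $\ve_c\ve$, and let $q',q''$ be the norms. Since $\vq$ is cube-free,
\begin{equation}\label{SizeQ}
q''\le\Nr(\ve_c)^2N_1N_2\ll H^4.
\end{equation}
We have $c\vo=\vq'\vr$, where $\vr=\vc\va\vd\vq''$ is prime to $\vq'$ and divisible by $\vM$. Let $\chi'$ be the component of $\chi_0$ modulo $\vq'$. It is primitive, so (b) forces $G(y)=\bar\chi'(y)G''(y)$ for a function $G''$ on $\vo/\vr$. This function is supported on $\vc$, and (a) gives $\|G''\|_2^2\le q/|(\vo/\vq')^\times|\ll q^\epsilon q''$.

Replace $a$ by $\bar\ell_1a$ and put $k=\ell_1\ell_2$. The sum over $a$ in $\Sigma$ factors as $\cC'\cC''$, where
$$\cC'=\sum_{a\in(\vo/\vq')^\times}\bar\chi'(a-j_1)\chi'(-k\bar a-j_2),\qquad \cC''(j_1,j_2,k)=\sum_{\substack{a\in(\vo/\vr)^\times\\ a\equiv1\bmod\vM}}G''(a-j_1)\overline{G''(-k\bar a-j_2)}.$$
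By Cauchy--Schwarz, $\cC''\ll q^\epsilon q''$. Also $\cC''$ vanishes unless $k\equiv-j_1j_2\bmod\vc$, which leaves $O(q'')$ classes modulo $\vr$. Therefore
\begin{equation}\label{CBd}
\sum_{h\in(\vo/\vr)^\times}|\cC''(j_1,j_2,h)|^2\ll q^\epsilon (q'')^3 .
\end{equation}
If $\ve=\ve_2$, then $j_2$ is prime to $\vq'$ and we substitute $z=j_2a$ in $\cC'$. If $\ve=\ve_1$, we substitute $z=-kj_1\bar a$. The two cases give
$$\cC'=\chi'(-j_2^2)\,q'K_{\bar\chi'}(k,-j_1j_2)\qquad\text{and}\qquad\cC'=\bar\chi'(-j_1^2)\,q'K_{\chi'}(k,-j_1j_2).$$
We write either formula as $\cC'=\zeta(j_1,j_2)\,q'K_\eta(k,-j_1j_2)$ with $|\zeta|=1$.

For $h\in(\vo/\vr)^\times$ define sequences on $\cB(Z)$ by
$$\alpha_h(k)=1_{k\equiv h\bmod\vr}\sum_{\ell_1\ell_2=k}x_1(\ell_1)\overline{x_2(\ell_2)},\qquad \gamma_h(m)=\sum_{j_1j_2=-m}\beta_1(j_1)\overline{\beta_2(j_2)}\zeta(j_1,j_2)\cC''(j_1,j_2,h).$$
Then $\Sigma=q'\sum_h\sum_{k,m}\alpha_h(k)\gamma_h(m)K_\eta(k,m)$. By (F2) and \eqref{CBd},
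$$\sum_h\|\alpha_h\|_2^2\ll q^\epsilon E^2,\qquad\sum_h\|\gamma_h\|_2^2\ll q^\epsilon(q'')^3\|\beta_1\|_2^2\|\beta_2\|_2^2 .$$
By \eqref{SizeZ} and \eqref{SizeQ} we have $Z\le q'$ and $Z/(q')^{1-1/r}\ll q^\epsilon H^{-2r-2}$. Theorem \ref{BilThm} modulo $\vq'$ and Cauchy--Schwarz in $h$ give
$$\Sigma\ll q^{1+\epsilon}H^{-1}E\,(q'')^{1/2}\|\beta_1\|_2\|\beta_2\|_2 .$$
Finally $(q'')^{1/2}\|\beta_1\|_2\|\beta_2\|_2\ll\Nr(\ve_c)\Nr(c)/X$, by \eqref{BetaBd} and \eqref{SizeQ}. This proves \eqref{Goal}.
\end{proof}

\section{Local Choices and Estimations}

\subsection{Non Archimedean Places}

\subsubsection{The Main Local Bound}

Let $\vf$, $Q$, $\eta$ and $K$ be as in \eqref{DefK}, and let $\psi$ be a primitive additive character of $\vo/\vf$. For $s\in\vo/\vf$ and $\bs=(s_1,\dots,s_{2n})\in(\vo/\vf)^{2n}$ put
\begin{equation}\label{DefTau}
K_s(k,m):=K(k,m)\psi(s(m-k)),\qquad\tau(\bs):=\Tr\big(K_{s_1}K_{s_2}^*\cdots K_{s_{2n-1}}K_{s_{2n}}^*\big).
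\end{equation}
Each $K_s$ is unitarily conjugate to $K$, so $|\tau(\bs)|\le Q$.

\begin{proposition}\label{LocTrace}
Let $n\geq2$, and let $\vf=\vp$ or $\vp^2$ for a prime $\vp$. If $s_1,\dots,s_{2n}$ occupy at least $n+2$ classes modulo $\vp$, then $|\tau(\bs)|\le C_n$, where $C_n\geq 1$ depends only on $n$.
\end{proposition}

Call an index $i$ \emph{simple} if $s_i\not\equiv s_j\bmod\vp$ for all $j\neq i$. If there are $u$ simple indices, there are at most $u+(2n-u)/2$ classes. So the hypothesis implies that at least four indices are simple, and this is all that we shall use.

\begin{lemma}\label{Wheel}
Put $\varepsilon_i=(-1)^i$ and read indices modulo $2n$. Then
$$\tau(\bs)=\frac{\eta(-1)^n}{Q^n}\sum_{z\in(\vo/\vf)^{2n}}\eta(R(z,\bs)),\qquad R(z,\bs):=\prod_{i=1}^{2n}\frac{z_i-s_i}{z_{i+1}-s_i}(z_i-z_{i+1})^{\varepsilon_i},$$
where the sum is restricted to those $z$ for which all the differences in $R$ are units.
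\end{lemma}

\begin{proof}
Expand $\eta(z+m)$ and $\bar\eta(z+k)$ in \eqref{DefK} into additive characters, and sum over $z$. We find, with a constant $\zeta$ of modulus one independent of $s$,
$$K_s(k,m)=\frac{\zeta}Q\sum_{x,y}\psi(-xk)U_s(x,y)\psi(ym),\qquad U_s(x,y)=Q^{-1/2}\eta(x-s)\bar\eta(y-s)\bar\eta(x-y).$$
Thus the Fourier transform conjugates $K_s$ to $\zeta U_s$. Since $U_s^*(x,y)=Q^{-1/2}\eta(x-s)\bar\eta(y-s)\eta(y-x)$, expanding the trace gives the formula.
\end{proof}

\subsubsection{Conductor $\vp$}

The definitions \eqref{DefK} and \eqref{DefTau} and Lemma \ref{Wheel} apply to any finite field $\Bbbk$ with $Q$ elements and any nontrivial characters $\eta$ and $\psi$.

\begin{lemma}\label{Channel}
The matrix $\Phi=Q^{-1}\sum_{s\in\Bbbk}K_s\otimes\overline{K_s}$ satisfies $\|\Phi\|_{S^4}\ll1$, with an absolute constant.
\end{lemma}

\begin{proof}
The entry of $\Phi$ at $((k,k'),(m,m'))$ is $K(k,m)\overline{K(k',m')}$ if $k'-k=m'-m$, and zero otherwise. So $\Phi$ is the direct sum over $h\in\Bbbk$ of the blocks
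$$B_h(k,m)=K(k,m)\overline{K(k+h,m+h)}.$$
Weil's bound gives $K(k,m)\ll Q^{-1/2}$ for all $k$ and $m$. It applies in every case because $z(z+m)/(z+k)$ has a simple pole at infinity. Hence the entries of $B_h$ are $O(Q^{-1})$, and $\|B_0\|_{S^4}\le\|B_0\|_{S^2}\ll1$.

By \eqref{Homog}, the $Q-1$ blocks with $h\neq0$ are conjugate to $B_1$ by permutations. We have
$$\|B_1\|_{S^4}^4=\sum_{m,m'}\Big|\sum_kB_1(k,m)\overline{B_1(k,m')}\Big|^2 .$$
The inner sum is $O(Q^{-3/2})$ when $0,-1,m,m'$ are distinct, by Lemma \ref{SumProd}. It is $O(Q^{-1})$ for the other $O(Q)$ pairs. So $\|B_1\|_{S^4}^4\ll Q^{-1}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{LocTrace} for $\vf=\vp$]
Let $\Bbbk=\vo/\vp$. Choose four simple indices, replace the corresponding $s_i$ by variables $\sigma=(\sigma_1,\dots,\sigma_4)$, and keep the other $s_i$ fixed. For a finite extension $\Bbbk'/\Bbbk$ and $\sigma\in(\Bbbk')^4$, let $\tau_{\Bbbk'}(\sigma)$ be the trace formed over $\Bbbk'$ with the character $\eta\circ\mathrm{N}_{\Bbbk'/\Bbbk}$. From $|\Tr A|^2=\Tr(A\otimes\bar A)$ we get
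$$|\Bbbk'|^{-4}\sum_{\sigma}|\tau_{\Bbbk'}(\sigma)|^2=\Tr(\Phi_1A_1\Phi_2A_2\Phi_3A_3\Phi_4A_4),$$
where each $\Phi_i$ is $\Phi$ or $\Phi^*$, formed over $\Bbbk'$, and each $A_i$ is a contraction. By H\"older's inequality for Schatten norms and Lemma \ref{Channel}, this is at most $\|\Phi\|_{S^4}^4\ll1$.

Let $Y\subset\mathbb{A}^4$ be the open set where the $\sigma_i$ differ from each other and from the fixed $s_j$. The original values form a point of $Y(\Bbbk)$. By Lemmas \ref{Wheel} and \ref{Lisse}, the functions $\tau_{\Bbbk'}$ on $Y$ are a signed sum of the trace functions of mixed lisse sheaves, of total rank at most $C_n$. By Lemma \ref{Pointwise}, the mean square bound implies $|\tau_\Bbbk|\le C_n$ at every point of $Y(\Bbbk)$.
\end{proof}

\subsubsection{Conductor $\vp^2$}

\begin{lemma}\label{Critical}
Let $s_1,\dots,s_{2n}$ lie in an algebraically closed field, and suppose that one of them differs from all the others. On the open set where the differences in $R$ are nonzero, the equations $\partial\log R/\partial z_i=0$ for $1\le i\le 2n$ have at most $3^{2n}$ solutions.
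\end{lemma}

\begin{proof}
After clearing denominators, the equations have degree at most $3$. By B\'ezout's inequality it suffices to show that the set of solutions is finite. The equations say that
$$y_i:=\frac1{z_i-s_i}+\frac{\varepsilon_i}{z_i-z_{i+1}}\qquad\text{satisfies}\qquad y_{i+1}=\frac1{z_{i+1}-s_i}+\frac{\varepsilon_i}{z_i-z_{i+1}}.$$
To a solution we attach the polynomials and scalars
$$P_i(x)=y_i(x-z_i)^2+(1+\varepsilon_i)(x-z_i),\qquad b_i=y_{i+1}-y_i=\frac{z_i-z_{i+1}}{(z_i-s_i)(z_{i+1}-s_i)}\neq0 .$$
At $x=s_i$, both $P_i$ and $P_{i+1}$ have value $\varepsilon_i/b_i$ and derivative $-1-\varepsilon_i(z_i+z_{i+1}-2s_i)/(z_i-z_{i+1})$. Thus
\begin{equation}\label{Billiard}
P_{i+1}=P_i+b_i(x-s_i)^2,\qquad P_i(s_i)=P_{i+1}(s_i)=\varepsilon_i/b_i,\qquad\sum_ib_i=0 .
\end{equation}
Moreover, as a binary quadratic form, $P_i$ has the constant discriminant $(1+\varepsilon_i)^2$.

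Suppose that the set of solutions contains an irreducible curve, and regard all these quantities as functions on it. The signs $\varepsilon_i$ play no further role, so we may renumber cyclically and assume that $s_1$ differs from all the other $s_i$. Fix a place of the function field, with absolute value $|\cdot|$. Let $|P|$ be the largest absolute value of a coefficient of $P$, and call $P_i$ \emph{large} if $|P_i|>1$.

Divide a large $P_i$ by a largest coefficient and reduce it at the place. The result is a nonzero binary quadratic form of discriminant zero. It has a unique root in $\mathbb{P}^1$, which we call the \emph{direction} of $P_i$. For any constant $s$ other than the direction, $|P_i(s)|=|P_i|>1$. So \eqref{Billiard} gives the following rule.
\begin{quote}
If one of $P_i,P_{i+1}$ is large with direction different from $s_i$, then $|b_i|<1$, and the other one is large with the same direction.
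\end{quote}

We claim that $|b_1|<1$ whenever $P_1$ or $P_2$ is large. If the direction is not $s_1$, this is the rule for $i=1$. If the direction is $s_1$, apply the rule successively to all $i\neq1$, forwards from $P_2$ or backwards from $P_{2n+1}=P_1$. We get $|b_i|<1$ for all $i\ne1$, and the claim follows from $\sum b_i=0$.

If neither $P_1$ nor $P_2$ is large, then $|b_1|\le1$. So $b_1$ has no pole at any place, and is a nonzero constant. By the claim, $P_1$ is then large at no place, so its coefficients are constant. By \eqref{Billiard} the same holds for every $P_i$. Since $z_i$ is a root of the nonzero polynomial $P_i$, all the $z_i$ are constant on the curve. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{LocTrace} for $\vf=\vp^2$]
The map $u\mapsto\eta(1+u)$ is a nontrivial additive character of $\vp/\vp^2$. In Lemma \ref{Wheel}, consider the $Q^n$ values of $z$ in one class modulo $\vp$. Their sum vanishes unless all the derivatives $\partial\log R/\partial z_i$ vanish modulo $\vp$ on that class. Lemma \ref{Critical} gives $|\tau(\bs)|\le3^{2n}$.
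\end{proof}

\subsection{Archimedean Places}

\subsubsection{Choice of the Test Function}

Let $\GG=\SL_2(\F_\infty)$, $b=M^{-1/d}$ and
$$g_x=\begin{pmatrix}1&x\\&1\end{pmatrix}\begin{pmatrix}b^{1/2}&\\&b^{-1/2}\end{pmatrix},\qquad\Gamma_1=\Big\{\gamma\in\SL_2(\vo):\gamma\equiv\begin{pmatrix}1&*\\0&1\end{pmatrix}\bmod\vM\Big\}.$$

\begin{lemma}\label{TestFn}
There is a function $\phi$ on $\Gamma_1\backslash\GG$, depending only on $\pi$, $\va$ and $\cK$, with the following properties.
\begin{itemize}
\item[(1)] If $m\in\va$ and $mb\in\cK$, then $\int_{\F_\infty/\vo}\phi(g_x)e(-mx)\,dx=\omega_\infty(b^{-1/2})M^{-1/2}\lambda(m\va^{-1})$.
\item[(2)] It is a finite sum $\phi(g)=\sum_i\int_\GG\phi_i(gh)f_i(h)\,dh$, with $f_i\in C_c^\infty(\GG)$ and $\phi_i$ bounded on $\Gamma_1\backslash\GG$.
\end{itemize}
\end{lemma}

\begin{proof}
The Kirillov model of $\pi_\infty$ contains $C_c^\infty(\F_\infty^\times)$. Let $\varphi\in\pi$ be a smooth pure tensor which is new at the finite places, and whose archimedean Whittaker function satisfies $W(\mathrm{diag}(y,1))=\Nr(y)^{1/2}\Nr(\va)^{-1/2}$ on $\cK$. Let $t$ be a finite idele generating $(\va\vd)^{-1}$, and put $\phi(g)=\varphi(g\,\mathrm{diag}(t,1))$. This function is left $\Gamma_1$-invariant because $\vM\subset\va\vd\vN$. With the usual normalization of the new vectors, its Fourier expansion is
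$$\phi(g)=\sum_{0\neq m\in\va}\frac{\lambda(m\va^{-1})}{\Nr(m\va^{-1})^{1/2}}W(\mathrm{diag}(m,1)g).$$
This gives (1). By the theorem of Dixmier \& Malliavin \cite{DM78}, $\varphi_\infty$ is a finite sum of vectors $\pi_\infty(f_i)\varphi_{i,\infty}$ with $f_i\in C_c^\infty(\GG)$ and $\varphi_{i,\infty}$ smooth. Smooth cusp forms are bounded, so (2) follows.
\end{proof}

\subsubsection{Upper Bounds for Truncation}

Fix $\Psi\in C_c^\infty(\GG)$. For $\rho\in\F_\infty^\times$ put
$$I_\rho(y_1,y_2):=\frac1{\Nr(\rho)}\int_{\F_\infty^2}\Psi\begin{pmatrix}\alpha&(\alpha\delta-1)/\rho\\ \rho&\delta\end{pmatrix}e\Big(\frac{y_1\alpha+y_2\delta}{\rho}\Big)\,d\alpha\,d\delta .$$

\begin{lemma}\label{Separate}
The function $I_\rho$ vanishes unless $\|\rho\|\ll1$. If $\Nr(\rho)\geq H^{-1}$, then on $\cK\times\cK$ we have, up to a negligible error,
$$I_\rho(y_1,y_2)=\int\xi_1(y_1)\overline{\xi_2(y_2)}\,d\mu(\xi_1,\xi_2).$$
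Here $\mu$ is a complex measure of total variation $O(q^\epsilon/\Nr(\rho))$, supported on pairs of unitary characters with $|\xi_i|_v\ll q^\epsilon H$ for all $v$.
\end{lemma}

\begin{proof}
The first assertion is clear. On the support of the integrand, $\alpha$ and $\delta$ are bounded and $|\alpha\delta-1|_v\ll|\rho|_v$ for all $v$. This region has volume $O(\Nr(\rho))$, because $|\alpha|_v\gg1$ there whenever $|\rho|_v$ is small. Hence $I_\rho\ll1$, and each derivative at the place $v$ costs a factor $O(|\rho|_v^{-1})$.

Multiply $I_\rho$ by a fixed smooth compactly supported function equal to $1$ on $\cK\times\cK$, and apply Fourier inversion on $(\F_\infty^\times)^2$. By integration by parts, the characters outside the region $|\xi_i|_v\le q^\epsilon|\rho|_v^{-1}$ contribute a negligible amount. This region has measure $O(q^\epsilon\Nr(\rho)^{-2})$, so Cauchy--Schwarz and Plancherel give the bound on the total variation. Finally, $\|\rho\|\ll1$ and $\Nr(\rho)\geq H^{-1}$ imply $|\rho|_v^{-1}\ll H$.
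\end{proof}

\begin{lemma}\label{Weights}
Let $V_1$ be supported in a fixed compact subset of $\F_\infty$, with derivatives of order $j\geq0$ bounded by $O_j((q^\epsilon H)^j)$. Let $c\in\vo$ with $0<\|c\|\ll M^{1/d}$, and put $\beta(j)=\widehat V_1(X^{1/d}j/c)$. Then the sum of $|\beta(j)|$ over $j\in\vo$ with $\|j\|>q^{2\epsilon}HE^{1/d}$ is negligible. For every nonzero ideal $\ve$,
$$\sum_{j\in\ve}|\beta(j)|^2\ll\frac{\Nr(c)}{X\Nr(\ve)}+1 .$$
\end{lemma}

\begin{proof}
The first claim follows by integration by parts, since $\|X^{1/d}j/c\|\gg\|j\|/E^{1/d}$. For the second, note that the lattice $X^{1/d}c^{-1}\ve$ has covolume $\Delta=X\Nr(\ve)/\Nr(c)$. The function $|\widehat V_1|^2$ is the Fourier transform of a bounded function supported in a fixed ball. By (F1) this ball contains $O(1+\Delta)$ points of the dual lattice. Poisson summation gives the bound $O((1+\Delta)/\Delta)$.
\end{proof}

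\section{Global Estimations}

\subsection{The Amplifier}

\begin{lemma}\label{Ampl}
We have $S_\va\ll q^\epsilon E^{-1}(|\cT|+X)$.
\end{lemma}

\begin{proof}
The Hecke relation $\lambda(\ell\vn)=\lambda(\ell)\lambda(\vn)-\omega(\ell\vo)\lambda(\ell^{-1}\vn)$ and (F3) give
$$\cT=S_\va\sum_{\ell\in\cL}|\lambda(\ell)|^2+O\Big(\frac XE\sum_{\ell\in\cL}|\lambda(\ell)|\Big),$$
and the error term is $O(X)$. It remains to show that $\sum_{\cL}|\lambda(\ell)|^2\gg E/\log E$.

Average $-L'/L(s,(\pi\otimes\xi)\times\tilde\pi)$ over the ray class characters $\xi$ modulo $\vM$, omitting the Euler factors at $\vM$. The result is a Dirichlet series with nonnegative coefficients, supported on the principal ray class. By \cite{JS81,Sh81}, each of these $L$-functions is holomorphic and nonzero on $\Re s\geq1$, except for a simple pole at $s=1$ when $\pi\otimes\xi\simeq\pi$. This happens at least for $\xi=1$. The Wiener--Ikehara theorem now gives the lower bound. The higher prime powers and the primes dividing $\vq$ can be discarded, because the Satake parameters at $\vp$ are at most $\Nr(\vp)^{7/64}$ \cite{BB11} and $E\geq q^{1/10}$.
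\end{proof}

\subsection{Opening the Square}

\begin{lemma}\label{Square}
We have
$$|\cT|^2\ll q^{1+\epsilon}\Big(M+\sum_c\frac{M}{\Nr(c)^2}\sup_{\xi_1,\xi_2}|\cO_c(\xi_1,\xi_2)|\Big),$$
where $c,\xi_1,\xi_2$ are as in Proposition \ref{OffDiag}.
\end{lemma}

\begin{proof}
Let $\Gamma\subset\Gamma_1$ be the subgroup of matrices whose lower left entry lies in $\vq\vM$. Its covolume in $\GG$ is $O(q^{1+\epsilon})$. Put $u(x)=\sum_mw(m)e(-mx)$. By Lemma \ref{TestFn},
$$M^{-1/2}|\cT|=\Big|\int_{\F_\infty/\vo}\phi(g_x)u(x)\,dx\Big|=\Big|\sum_i\int_{\Gamma\backslash\GG}\phi_i(h)\int_{\F_\infty/\vo}u(x)\sum_{\gamma\in\Gamma}f_i(g_x^{-1}\gamma h)\,dx\,dh\Big|.$$
Apply Cauchy--Schwarz in $(i,h)$ and unfold. With $\Psi(g)=\sum_i\int_\GG f_i(gh)\overline{f_i(h)}\,dh$, we obtain
\begin{equation}\label{Pretrace}
|\cT|^2\ll q^{1+\epsilon}M\int_{(\F_\infty/\vo)^2}u(x_1)\overline{u(x_2)}\sum_{\gamma\in\Gamma}\Psi(g_{x_1}^{-1}\gamma g_{x_2})\,dx_1\,dx_2 .
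\end{equation}

Write $\gamma=\left(\begin{smallmatrix}a&a''\\c&a'\end{smallmatrix}\right)$. If $c=0$, the support of $\Psi$ restricts $a$ to a fixed finite set of units and forces $\|ax_2+a''-a^{-1}x_1\|\ll b$. The sum of these terms is a kernel whose absolute value has integral $O(b^d)$ in either variable. By Schur's test, they contribute $O(M^{-1}\|w\|_2^2)=O(q^\epsilon)$ to the integral in \eqref{Pretrace}.

Now fix $c\neq0$, and put $\alpha=a-cx_1$, $\delta=a'+cx_2$ and $\rho=cb$. Then
$$g_{x_1}^{-1}\gamma g_{x_2}=\begin{pmatrix}\alpha&(\alpha\delta-1)/\rho\\ \rho&\delta\end{pmatrix}.$$
The matrices in $\Gamma$ with lower left entry $c$ correspond to the pairs $(a,a')\in\vo^2$ with $aa'\equiv1\bmod c$ and $a\equiv1\bmod\vM$. Summing over $a$ and $a'$ within their classes modulo $c$ unfolds the integral to $\F_\infty^2$. After the change of variables to $(\alpha,\delta)$, the contribution of $c$ to the integral is
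$$\frac1{M\Nr(c)}\sum_{m_1,m_2}w(m_1)\overline{w(m_2)}\,I_{\rho}(m_1b,m_2b)\sum_{a}e\Big(-\frac{m_1a+m_2\bar a}c\Big),$$
with $a$ as in \eqref{DefO}. Since $\Nr(\rho)=\Nr(c)/M\geq H^{-1}$, Lemma \ref{Separate} completes the proof.
\end{proof}

\subsection{The Averaged Matrix}

\begin{lemma}\label{GlobTrace}
Let $\vf$ be cube-free, of sufficiently large norm $Q$. Let $r\geq2$ and $Z_1=Q^{1-1/r}$. There is a matrix $\widetilde K$ indexed by $\vo/\vf$ which agrees with $K$ on $\cB(Z_1)\times\cB(Z_1)$ and satisfies $\|\widetilde K\|_{S^{2r+2}}\ll Q^\epsilon$.
\end{lemma}

\begin{proof}
Fix a smooth function $\Omega_0$ on $\F_\infty$, equal to $1$ for $\|x\|\le2$ and supported in $\|x\|\le3$. Put
$$\Omega(h)=\sum_{x\equiv h\bmod\vf}\Omega_0(x/Z_1^{1/d})=\sum_{s\bmod\vf}\mu(s)\psi(sh),\qquad\widetilde K=\sum_s\mu(s)K_s ,$$
where the second equality defines $\mu$. Then $\widetilde K(k,m)=K(k,m)\Omega(m-k)$. By (F1) we have $\Omega(m-k)=1$ for $k,m\in\cB(Z_1)$.

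By Poisson summation, $\Omega(h)=Z_1Q^{-1}\sum\widehat\Omega_0(Z_1^{1/d}x)e(xh)$, where $x$ runs over $(\vf\vd)^{-1}$. For $\ve\mid\vf$, a class of $s$ modulo $\ve$ corresponds to a coset of $\ve(\vf\vd)^{-1}$. So (F1) gives, uniformly in $s_0$,
\begin{equation}\label{MuBd}
\sum_{s\equiv s_0\bmod\ve}|\mu(s)|\ll\Nr(\ve)^{-1}+Q^{-1/r}.
\end{equation}

Put $n=r+1$. Expanding the trace of $(\widetilde K\widetilde K^*)^n$, we have
\begin{equation}\label{Expand}
\|\widetilde K\|_{S^{2n}}^{2n}\le\sum_{\bs}|\mu(s_1)\cdots\mu(s_{2n})|\,|\tau(\bs)| .
\end{equation}
By the Chinese remainder theorem, $\tau(\bs)$ is the product of the local traces $\tau_\vp(\bs)$ over $\vp\mid\vf$. For squarefree $\ve\mid\vf$, let $Q_\ve$ be the norm of the part of $\vf$ supported on $\ve$. Since $\vf$ is cube-free, $Q_\ve\le\min(\Nr(\ve)^2,Q)$.

Let $\ve_j$ be the product of the primes $\vp\mid\vf$ such that $s_j\equiv s_i\bmod\vp$ for some $i<j$. If $\vp$ divides exactly $\nu$ of the ideals $\ve_j$, then the $s_i$ occupy $2n-\nu$ classes modulo $\vp$. For $\nu\le r-1=n-2$, Proposition \ref{LocTrace} applies. For $\nu\geq r$ we use $|\tau_\vp|\le Q_\vp$. In both cases $|\tau_\vp(\bs)|\le C_nQ_\vp^{\nu/r}$. Hence
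$$|\tau(\bs)|\ll Q^\epsilon\prod_{j=1}^{2n}Q_{\ve_j}^{1/r}.$$

The ideal $\ve_j$ depends only on $s_1,\dots,s_j$. Given $s_1,\dots,s_{j-1}$, the condition $\ve_j=\ve$ confines $s_j$ to fewer than $2n$ classes modulo each prime of $\ve$, hence to $O(Q^\epsilon)$ classes modulo $\ve$. By \eqref{MuBd}, and since $r\geq2$,
$$\sum_{s_j}|\mu(s_j)|Q_{\ve_j}^{1/r}\ll Q^\epsilon\sum_{\ve}Q_\ve^{1/r}\big(\Nr(\ve)^{-1}+Q^{-1/r}\big)\ll Q^{\epsilon}.$$
Summing in \eqref{Expand} over $s_{2n},s_{2n-1},\dots,s_1$, in this order, proves the lemma.
\end{proof}

\section{Appendix}

In this section $\Bbbk$ is a finite field with $Q$ elements, and $\eta$ is a nontrivial character of $\Bbbk^\times$. Sheaves are $\ell$-adic, for a prime $\ell$ invertible in $\Bbbk$, and we fix an isomorphism $\overline{\mathbb{Q}}_\ell\simeq\mathbb{C}$. We use the Grothendieck trace formula and Deligne's theorems \cite[3.3.1, 3.4.1]{De80}. They say that $R^if_!$ takes a mixed sheaf of weights $\le w$ to a mixed sheaf of weights $\le w+i$, and that the irreducible constituents of a mixed lisse sheaf are pure.

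\subsection{A Sum of Products}

\begin{lemma}\label{SumProd}
If $0,-1,m,m'\in\Bbbk$ are distinct, then, with an absolute constant,
$$\sum_{k\in\Bbbk}K(k,m)\,\overline{K(k,m')}\;\overline{K(k+1,m+1)}\,K(k+1,m'+1)\ll Q^{-3/2}.$$
\end{lemma}

\begin{proof}
For $km\neq0$ we have $K(k,m)=Q^{-1/2}\eta(m)F(k/m)$, where
$$F(x)=Q^{-1/2}\sum_{x_1x_2=x}\eta(1-x_1)\bar\eta(1-x_2).$$
Up to a constant of modulus one, $F$ is the trace function of Katz's hypergeometric sheaf $\mathcal F$ with characters $(1,1;\eta,\bar\eta)$, normalized to weight zero. By \cite[Theorem 8.4.2]{Ka90}, $\mathcal F$ is lisse of rank $2$ on $\mathbb{P}^1-\{0,1,\infty\}$, pure, tame and geometrically irreducible. Its local monodromy at $0$ is a single unipotent block. At $1$ it is a pseudoreflection of trivial determinant, so it is again a nontrivial unipotent.

On $U=\mathbb{A}^1-\{0,-1,m,m'\}$, the summand is a constant of modulus $Q^{-2}$ times the trace function of $\mathcal V=\mathcal V_1\otimes\mathcal V_2\otimes\mathcal V_3\otimes\mathcal V_4$. Here the $\mathcal V_i$ are pullbacks of $\mathcal F$ or its dual by affine maps. Their finite singularities are, in order,
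$$\{0,m\},\qquad\{0,m'\},\qquad\{-1,m\},\qquad\{-1,m'\}.$$

Let $\mathfrak g$ be the Lie algebra of the geometric monodromy group of $\bigoplus\mathcal V_i$. The logarithms of the local monodromies at $0$ and at $m$ are elements $(N_1,N_2,0,0)$ and $(N_1',0,N_3',0)$ of $\mathfrak g$, with $N_1$ and $N_1'$ nonzero and nilpotent. Since $\mathcal V_1$ is irreducible, we may conjugate the second element so that $\ker N_1'\neq\ker N_1$. In a basis adapted to these two lines, $[N_1,N_1']$ is diagonal with nonzero entries. So the element $([N_1,N_1'],0,0,0)$ of $\mathfrak g$ acts invertibly on $\mathcal V$.

Hence $\mathcal V$ has no geometric coinvariants, and $H^2_c(U_{\bar\Bbbk},\mathcal V)=0$. By tameness, $H^1_c$ has dimension $3\cdot16$. So the sum over $U(\Bbbk)$ is $O(Q^{-3/2})$. The four omitted points contribute $O(Q^{-2})$ by Weil's bound.
\end{proof}

\subsection{Sums over Configuration Spaces}

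\begin{lemma}\label{Lisse}
Let four of $s_1,\dots,s_{2n}$ be coordinates on $\mathbb{A}^4$, and let the others be fixed elements of $\Bbbk$. Let $Y\subset\mathbb{A}^4$ be the open set where the four coordinates differ from each other and from the fixed elements. Then the normalized sum of Lemma \ref{Wheel}, formed over the finite extensions of $\Bbbk$, is a signed sum of the trace functions of mixed lisse sheaves on $Y$. Their total rank is bounded in terms of $n$ only.
\end{lemma}

\begin{proof}
The factor $\eta(-1)^nQ^{-n}$ is a constant twist, so we ignore it. The distinct values among the $s_j$, together with $\infty$, are $m\geq5$ disjoint sections of $\mathbb{P}^1\times Y$. They define a map $Y\to M_{0,m}$ to the moduli space of pointed rational curves.

Partition the domain of summation according to which of the equalities $z_i=z_j$ and $z_i=s_j$ hold. The number of parts is bounded in terms of $n$. Each nonempty part is the space of $N\le2n$ distinct points of $\mathbb{P}^1$ avoiding the $m$ sections, that is,
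$$f:M_{0,m+N}\times_{M_{0,m}}Y\longrightarrow Y .$$
The function $R$ is invertible on it, and defines a Kummer sheaf $\cL_\eta(R)$ of rank one and weight zero. The sum over this part is the alternating sum of the trace functions of the mixed sheaves $R^if_!\cL_\eta(R)$.

We show that these sheaves are lisse. The space $\overline M_{0,m+N}$ is smooth and proper, and its boundary is a divisor with normal crossings \cite{Kn83}. Each boundary stratum lying over $M_{0,m}$ is a product of some $M_{0,m+N'}$ with other spaces $M_{0,j}$. It maps to $M_{0,m}$ by the forgetful map of the first factor, which is smooth. Therefore $\overline M_{0,m+N}\times_{\overline M_{0,m}}Y$ is a smooth and proper compactification of $f$, whose boundary is a divisor with normal crossings relative to $Y$. The sheaf $\cL_\eta(R)$ is tame along the boundary, since its order is prime to the characteristic. In this situation the sheaves $R^if_!$ are lisse \cite[Th.\ finitude, Appendice]{SGA}.

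Finally, Katz \cite[Theorem 12]{Ka01} bounds the sum of the compactly supported Betti numbers of a Kummer sheaf on an affine variety. His bound depends only on the number of variables and on the number and degrees of the polynomials involved. Here these are bounded in terms of $n$.
\end{proof}

\subsection{From Mean Squares to Pointwise Bounds}

The last lemma is a standard consequence of the theory of weights.

\begin{lemma}\label{Pointwise}
Let $Y/\Bbbk$ be smooth and geometrically connected of dimension $D$. Let $\tau_{\Bbbk'}$ be a signed sum of the trace functions of mixed lisse sheaves on $Y$, of total rank at most $C$. If $\sum_{y\in Y(\Bbbk')}|\tau_{\Bbbk'}(y)|^2\ll|\Bbbk'|^D$ as $\Bbbk'$ runs over the finite extensions of $\Bbbk$, then $|\tau_\Bbbk(y)|\le C$ for all $y\in Y(\Bbbk)$.
\end{lemma}

\begin{proof}
After semisimplifying and cancelling, $\tau$ is the trace function of $\sum n_i\mathcal G_i$. Here the $n_i$ are nonzero integers, the $\mathcal G_i$ are pairwise non-isomorphic irreducible pure lisse sheaves, and $\sum|n_i|\operatorname{rank}\mathcal G_i\le C$. We may assume that the sum is not empty. It suffices to show that the largest weight $w$ is at most $0$.

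For $[\Bbbk':\Bbbk]=\nu\to\infty$, the trace formula and Deligne's bound give
$$|\Bbbk'|^{-D-w}\sum_{y\in Y(\Bbbk')}|\tau_{\Bbbk'}(y)|^2=\sum_{i,j}n_in_j\Tr(\mathrm{Fr}^\nu\mid W_{ij})+o(1).$$
Here $i,j$ run over the constituents of weight $w$, and $W_{ij}$ is the space of geometric coinvariants of $\mathcal G_i\otimes\mathcal G_j^\vee$. The eigenvalues of Frobenius on $W_{ij}$ have modulus one. The tensor product is semisimple, so by Schur's lemma the eigenvalue $1$ occurs once if $i=j$, and does not occur otherwise. The Ces\`aro mean in $\nu$ of the right side therefore tends to $\sum n_i^2>0$. By hypothesis the left side is $O(Q^{-\nu w})$. Hence $w\le0$.
\end{proof}

\end{document}
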